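\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\rme}{\mathrm e}
\newcommand{\rmi}{\mathrm i}
\newcommand{\rmd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Random matrix statistics for the quantum graphs\\ of chaotic interval maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

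\begin{abstract}
We prove the Bohigas--Giannoni--Schmit conjecture for the quantum graphs of piecewise linear Markov maps of the interval, in the form predicted by Tanner and by Pako\'nski, \.Zyczkowski and Ku\'s. For every quantization, and all rationally independent bond lengths of comparable size, the level spacings and all local correlations converge in the semiclassical limit to those of the Gaussian Unitary Ensemble if and only if the map is ergodic. Otherwise they obey the Berry--Robnik law. The proof shows first that the scattering matrix of the graph, opened at finitely many random bonds, becomes Haar distributed.
\end{abstract}

\section{Introduction}

The conjecture of Bohigas, Giannoni and Schmit \cite{BGS} concerns one classical system and the quantum problems which converge to it. If the classical motion is chaotic, the energy levels should be correlated like the eigenvalues of a large random matrix. Quantum graphs were put forward as a testing ground by Kottos and Smilansky \cite{KS}, and Berkolaiko and Winn \cite{BW} saw in them the best prospect for a proof. A graph has two natural spectra, and \cite{BW} shows that their statistics agree when the bond lengths approach a common value. It does not determine what those statistics are.

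An arbitrary sequence of graphs has no classical limit. The standard families which do have one are the binary graphs of Tanner \cite{Tan}, whose limit is the doubling map, and their generalization by Pako\'nski, \.Zyczkowski and Ku\'s \cite{PZK} to piecewise linear maps. In this article we determine the local statistics of both spectra for all of these families. The graphs, their scattering matrices and their lengths are deterministic, the degrees stay bounded, and the only average taken is over the energy.

Section \ref{sec:graphs} introduces the graphs and section \ref{sec:results} states the results. In section \ref{sec:tools} we study what happens to a unitary matrix when its bonds are closed one at a time with random phases. Section \ref{sec:appl} applies this to interval maps.

\section{Quantum graphs of interval maps}\label{sec:graphs}

\subsection{Maps and their quantizations}

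Divide $[0,1]$ into $M$ equal \emph{base cells}; endpoints of intervals are ignored throughout. By a \emph{Markov map} we mean a map $f:[0,1]\to[0,1]$ which preserves Lebesgue measure and sends each base cell affinely onto a union of base cells. This is the class of \cite{PZK}. The slopes are non-zero integers, and slopes $\pm1$ are allowed.

For a multiple $N$ of $M$, let $I_1,\dots,I_N$ be the partition into $N$ equal cells. Each $f(I_x)$ is a union of cells. Write $x\to y$ if $I_y\subset f(I_x)$. Put $B_{xy}=1/|f'|$, with the slope taken on $I_x$, if $x\to y$, and $B_{xy}=0$ otherwise. The matrix $B$ is doubly stochastic.

Fix $c_0>0$. A \emph{quantization} of $f$ is a sequence of $N\times N$ unitary matrices $S$, with $N\to\infty$ through multiples of $M$, such that
\begin{equation}\label{eq:quant}
|S_{xy}|^2\ge c_0\quad\text{if }x\to y,\qquad S_{xy}=0\quad\text{otherwise}.
\end{equation}
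The definition in \cite{PZK,BKS} is the special case $|S_{xy}|^2=B_{xy}$. We regard $S$ as the bond scattering matrix of a directed graph and call its indices \emph{bonds}. A \emph{path} of length $t$ is a sequence $x_0\to\dots\to x_t$.

The doubling map, with $N$ even, gives Tanner's binary graphs, which are the de Bruijn graphs when $N$ is a power of two. More generally, take a strongly connected digraph with $M$ edges in which all in- and out-degrees equal $d\ge2$. Assign the base cells to its edges, ordered by initial vertex, and map the cell of each edge onto the cells of the $d$ edges that follow it. This map is ergodic. For $N=Md^n$ its graphs are the iterated line digraphs of \cite{PTZ}, and \eqref{eq:quant} permits any unitary vertex matrices with entries bounded away from zero.

\subsection{Spectral quantities}

Give the bonds positive lengths $L=(L_1,\dots,L_N)$ with sum $|L|$. We always assume that
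\begin{equation}\label{eq:lengths}
L_1,\dots,L_N\text{ are linearly independent over }\mathbb Q,\qquad L_{\max}\le C_0L_{\min},
\end{equation}
with $C_0$ independent of $N$. For $\theta\in\R^N$ put $U(\theta)=\rme^{\rmi\theta}S$, where $\rme^{\rmi\theta}$ is diagonal. Following \cite{BW}, the \emph{$\lambda$-spectrum} consists of the positive roots $\lambda_1\le\lambda_2\le\cdots$ of
\[
\det[1-U(\lambda L)]=0,
\]
and the \emph{$\theta$-spectrum} consists of the ordered eigenphases $\vartheta_j(\lambda)$ of $U(\lambda L)$, extended $2\pi$-periodically. Their spacing distributions are given, for bounded continuous $h$, by
\begin{align*}
P_\lambda[h]&=\lim_{n\to\infty}\frac1n\sum_{j=1}^nh\Big(\frac{|L|}{2\pi}(\lambda_{j+1}-\lambda_j)\Big),\\
P_\theta[h]&=\lim_{\Lambda\to\infty}\frac1\Lambda\int_0^\Lambda\frac1N\sum_{j=1}^Nh\Big(\frac N{2\pi}\big(\vartheta_{j+1}(\lambda)-\vartheta_j(\lambda)\big)\Big)\rmd\lambda .
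\end{align*}

The line $\lambda L$ is equidistributed modulo $2\pi$, so energy averages are averages over a torus \cite{BG,BW}. Accordingly, let the phases $\theta_x$ be independent and uniform on $[0,2\pi)$. For a positive vector $v$ with sum one, define the stationary point process
\[
\Xi_v=\{t\in\R:\det[1-U(\theta+2\pi tv)]=0\},
\]
with points counted with multiplicity. For $v=L/|L|$ this is the $\lambda$-spectrum, scaled to unit density and seen from a point chosen uniformly in a long interval (see section \ref{sec:spectral}). For $v=(1/N,\dots,1/N)$ it is the reflected $\theta$-spectrum at unit density. We write $\Xi_\lambda$ and $\Xi_\theta$ for these two processes.

Finally, let $A$ be a set of bonds with complement $c$, and write $U=U(\theta)$. Cutting the bonds of $A$ and attaching leads gives the scattering matrix
\begin{equation}\label{eq:UA}
U^A=U_{AA}+U_{Ac}(1-U_{cc})^{-1}U_{cA}.
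\end{equation}
The inverse exists almost surely, since $\det(1-U_{cc})$ is a polynomial in the $\rme^{\rmi\theta_x}$ with constant term one.

\section{Main results}\label{sec:results}

All three theorems below are derived from Proposition \ref{prop:main}.

\subsection{Eigenvalue statistics}

Tanner \cite{Tan} computed the form factor of small binary graphs and observed that it approaches the random matrix form factor. On numerical evidence, \cite{PZK} predicted the local statistics of the circular unitary ensemble for chaotic Markov maps, however small their entropy, and \cite{PTZ} made the same conjecture for iterated line digraphs. Rigorous work on these families includes quantum ergodicity \cite{BKS} and a pointwise Weyl law \cite{Shou}. Neither reaches the scale of the level spacing.

For other graphs, universality has been derived by non-rigorous supersymmetric methods \cite{GA,PW}. Mesoscopic statistics of random quantum graphs are treated in \cite{MO}, where the conjecture is described as open for every family of quantum graphs. Bulk universality at fixed degree was recently proved for the adjacency matrices of random regular graphs \cite{HHW,OAI}, in \cite{HHW} through the loop equations of \cite{BH}. Those proofs resample the edges of a locally tree-like random graph. Here the graph is fixed, and it is far from a tree: the undirected de Bruijn graph is covered by short cycles.

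Let $\mathrm{Sine}$ be the determinantal process with kernel $\sin\pi(s-t)/\pi(s-t)$, and let $p_{\rm GUE}$ be its spacing density \cite{Mehta}.

\begin{theorem}\label{thm:gue}
Let $f$ be an ergodic Markov map. For every quantization of $f$ and all lengths satisfying \eqref{eq:lengths}, the processes $\Xi_\lambda$ and $\Xi_\theta$ converge in law to $\mathrm{Sine}$ as $N\to\infty$. Their correlation measures of every order converge vaguely to those of $\mathrm{Sine}$, and for every bounded continuous $h$,
\[
\lim_{N\to\infty}P_\lambda[h]=\lim_{N\to\infty}P_\theta[h]=\int_0^\infty h(s)\,p_{\rm GUE}(s)\,\rmd s .
\]
\end{theorem}

For a general Markov map the base cells fall into communicating classes. Each class is invariant, because $f$ preserves measure. Call a class \emph{periodic} if all its slopes are $\pm1$, and \emph{chaotic} otherwise. The next theorem gives the law of Berry and Robnik \cite{BR}, as suggested in \cite{PZK}, where the purely periodic case is worked out.

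\begin{theorem}\label{thm:br}
Let $f$ be any Markov map, with a quantization and lengths as above. Suppose that the fractions of the total length carried by the chaotic classes tend to $m_1,\dots,m_d$, and put $m_0=1-\sum_{i\ge1} m_i$. Then $\Xi_\lambda$ converges in law to the independent superposition of a Poisson process of intensity $m_0$ and sine processes of intensities $m_1,\dots,m_d$. The same holds for $\Xi_\theta$, with the Lebesgue measures of the classes as weights. In particular, either process converges to $\mathrm{Sine}$ if and only if $f$ is ergodic.
\end{theorem}

\begin{remark}
The limit $L_{\max}-L_{\min}\to0$ of \cite{BW} is not needed here. On the other hand, we obtain no rate of convergence, and we say nothing about the eigenphases of $U(\lambda L)$ at a single value of $\lambda$.
\end{remark}

\subsection{Scattering statistics}

Bl\"umel and Smilansky \cite{BS} proposed that chaotic scattering is described by Dyson's circular ensembles. For a unitary matrix $S$ and $k\ge1$, choose an ordered set $A$ of $k$ bonds uniformly at random, attach independent uniform phases $\chi_1,\dots,\chi_k$ to the leads, and put
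\[
\Sigma_k(S)=\rme^{\rmi\chi}\,U^A\,\rme^{-\rmi\chi}.
\]
Here $A$, $\chi$ and $\theta$ are independent.

\begin{theorem}\label{thm:cue}
For every quantization of an ergodic Markov map and every $k$, the law of $\Sigma_k(S)$ converges to Haar measure on $\mathrm U(k)$.
\end{theorem}

\section{Main tools}\label{sec:tools}

In this section $S$ is an $n\times n$ unitary matrix, $n$ is large and $\ell=\log n$. A quantity is \emph{negligible} if it is $O(\ell^{-c})$ for every $c$. Constants $C$ may depend on fixed exponents. Inner products are linear in the second argument, and $\|\cdot\|$ is the Euclidean or operator norm.

\subsection{The main proposition}

To a matrix $S$ we attach
\[
P_{xy}=|S_{xy}|^2,\qquad Q_{xy}=S_{xy}\overline{S_{yx}} .
\]
The first is the classical transition matrix. The second is Hermitian and measures what is left of time-reversal symmetry.

\begin{proposition}\label{prop:main}
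Consider a sequence of unitary matrices $S$ of sizes $n\to\infty$. Suppose that $n^{-1}\sum_{x,y}P_{xy}^2$ is negligible. Suppose also that $1-Q$, and the restriction of $1-P$ to vectors with sum zero, have inverses of norm at most $K=\ell^{c_1}$, for a fixed $c_1\ge1$. Then for every $k$ the law of $\Sigma_k(S)$ converges to Haar measure.
\end{proposition}

The matrices \eqref{eq:quant} do not satisfy the first hypothesis; section \ref{sec:scatt} reduces them to matrices which do.

The proof closes bonds one after another. In sections \ref{sec:classical} and \ref{sec:clean} we show that the classical dynamics on the remaining bonds becomes almost perfectly mixing and stays so. Section \ref{sec:overlap} deduces that scattering states are nearly Gaussian while many bonds are still open. A bound on tensor powers, proved in section \ref{sec:tensor}, carries this down to a bounded number of open bonds with an error that still tends to zero.

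Closing a bond is the projection of Neretin \cite{Ner}, which underlies the virtual isometries of \cite{BNN}. The idea of controlling a random sequence of Schur complements by a matrix martingale comes from approximate Gaussian elimination \cite{KySa,Cohen}.

\subsection{Closing a bond}

In \eqref{eq:UA} we call the bonds of $A$ \emph{open} and the others \emph{closed}. Every $\phi\in\CC^A$ has a unique extension $\psi=\Psi^A\phi$ with $(U\psi)_x=\psi_x$ on the closed bonds, and $U\psi$ restricts to $U^A\phi$ on $A$. It follows that $U^A$ is unitary and that $(U^A)^{A'}=U^{A'}$ for $A'\subset A$. Moreover $U^A=\rme^{\rmi\theta_A}S^A$, where $S^A$ depends only on the phases of the closed bonds. So we may close bonds in any order. If the order is chosen without looking at the open phases, these remain independent and uniform given the past.

While bonds are being closed, $S,P,Q$ refer to the current matrix $S^A$, and a prime marks the next one. Closing $a$ imposes $\psi_a=z(S\psi)_a$, with $z=\rme^{\rmi\theta_a}$. Therefore
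\begin{equation}\label{eq:close}
S'_{xy}=S_{xy}+wS_{xa}S_{ay},\qquad w=\frac z{1-zS_{aa}},
\end{equation}
after which row and column $a$ are deleted. We close a single bond only when $P_{aa}\le1/4$. Writing $\E_w$ for the average over $z$, we then have
\[
|w|\le2,\qquad \E_ww=\E_ww^2=0,\qquad \E_w|w|^2=(1-P_{aa})^{-1}.
\]

Let $s_a$ be the diagonal matrix with entries $s_{ax}=(P_{ax}+P_{xa})^{1/2}$, so that $\sum_as_a^2\le2$. For $W=P$ and for $W=Q$,
\begin{equation}\label{eq:W}
W'-W=s_aRs_a\quad\text{with }\|R\|\le8,\qquad \E_wW'_{xy}=W_{xy}+\frac{W_{xa}W_{ay}}{1-W_{aa}} .
\end{equation}
Indeed, $P'_{xy}-P_{xy}$ is the sum of $wS_{xa}\overline{S_{xy}}S_{ay}$, its conjugate, and $|w|^2P_{xa}P_{ay}$. Apart from the factor $w$, $\bar w$ or $|w|^2$, each of these matrices is a contraction multiplied on both sides by diagonal matrices dominated by $s_a$. The same is true for $Q$. The difference $W'-\E_wW'$ has a representation of the same form, and all this holds for principal blocks as well. Thus, on average, closing a bond performs Gaussian elimination on $1-W$.

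For vectors in a Hilbert space and an integer $q\ge2$,
\begin{equation}\label{eq:taylor}
\|\alpha+\beta\|^{2q}\le\|\alpha\|^{2q}+2q\|\alpha\|^{2q-2}\Re\langle\alpha,\beta\rangle+C\big(\|\alpha\|^{2q-2}\|\beta\|^2+\|\beta\|^{2q}\big).
\end{equation}
Suppose that vectors $\alpha_b$, indexed by a block on which $P\le\mu$ entrywise, change by $\alpha_b'=\alpha_b+wS_{ab}\alpha_a$. With $\phi_b=\|\alpha_b\|^2$ we obtain
\begin{equation}\label{eq:power}
\E_w\sum_{b\ne a}(\phi_b')^q\le\sum_b\phi_b^q-\phi_a^q+C\Big(\phi_a\sum_bP_{ab}\phi_b^{q-1}+\mu\phi_a^q\Big).
\end{equation}
The same holds with $P_{ba}$ if the coefficient is $wS_{ba}$ or its conjugate.

\subsection{Stability of the classical dynamics}\label{sec:classical}

We use Freedman's inequality in the form \cite[Corollary 1.3]{Tropp}. Let $\Delta_t$ be $n\times n$ martingale differences with $\|\Delta_t\|\le b$, and let $\E_t$ denote expectation given the past. If $\sum_t\E_t\Delta_t\Delta_t^*$ and $\sum_t\E_t\Delta_t^*\Delta_t$ have norm at most $\sigma^2$, then the probability that some partial sum has norm at least $x$ is at most $2n\exp(-x^2/(2\sigma^2+2bx/3))$.

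A \emph{run} is a finite sequence of steps of the following kind. At step $t$ a bond $a$ is drawn uniformly from a set of $k_t$ open bonds determined by the past. We require $\sum_t1/k_t\le\ell^2$.

\begin{lemma}\label{lem:noise}
Along a run let $\Delta_t=X_ts_aR_ts_aX_t$ be matrices of size at most $n$. Suppose that $X_t$ is determined by the past, $\|X_t\|\le K$ and $\|R_t\|\le16$, and that $R_t=0$ unless $\|s_a\|^2\le2\mu$, where $\mu\le1$. Then with probability at least $1-n^{-2}$ all partial sums of $\Delta_t-\E_t\Delta_t$ have norm at most $CK^2\mu^{1/2}\ell^2$.
\end{lemma}

\begin{proof}
We have $\|\Delta_t\|\le CK^2\mu$ and $\Delta_t\Delta_t^*\le CK^2\mu\,X_ts_a^2X_t^*$. Since $\sum_as_a^2\le2$, this gives $\|\E_t\Delta_t\Delta_t^*\|\le CK^4\mu/k_t$, and likewise for $\Delta_t^*\Delta_t$. Apply Freedman's inequality with $\sigma^2=CK^4\mu\ell^2$.
\end{proof}

Now divide the open bonds into a set $A$ of \emph{good} bonds and a set $E$ of \emph{exceptional} ones, and restrict $P$ and $Q$ to $A\times A$. Let $J$ be the orthogonal projection onto the constants in $\CC^A$, and $\Pi=1-J$. Put
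\[
\eps(A)=\max\{\|\Pi P\Pi\|,\|Q\|\},\qquad
\rho(A)=\max_{x\in A}\max\Big\{\sum_{y\in A}P_{xy}^2,\sum_{y\in A}P_{yx}^2\Big\}.
\]
Neither increases when bonds are moved from $A$ to $E$. The row sums of the block $P$ fall short of one by at most $|E|$ in total, and so do its column sums. Hence, on $A\times A$,
\begin{equation}\label{eq:PJ}
\|P-J\|\le\eps(A)+2(|E|/|A|)^{1/2},\qquad P_{xy}\le\rho(A)^{1/2}.
\end{equation}

\begin{lemma}\label{lem:stable}
Let $n$ be large, $|A|\le n$, $|E|\le\ell^{-20}n$, $\eps(A)\le\ell^{-10}$ and $\rho(A)\le\ell^{-100}$. Close good bonds along a run which leaves at least $n/2$ of them open. With probability at least $1-1/n$, the quantity $\eps$ never exceeds its initial value by more than $\ell^{-12}$, and $\rho$ never exceeds its initial value by more than $\ell^{-102}$.
\end{lemma}

\begin{proof}
Stop the run after the first violation. Before that time $\rho\le\bar\rho:=2\ell^{-100}$, the entries of $P$ are at most $\mu:=2\ell^{-50}$, and $\|P-J\|,\|Q\|\le5\ell^{-10}$.

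The ranges of the successive projections $\Pi$ decrease. So the current $\Pi P\Pi$ is a compression of its initial value plus the sum of the increments $\Delta_t=\Pi(P'-P)\Pi$. By \eqref{eq:W}, $\E_t\Delta_t=k_t^{-1}\Pi(P-J)D(P-J)\Pi$ for a diagonal matrix $D$ of norm at most two. These means add up to at most $C\ell^{-18}$ in norm. Lemma \ref{lem:noise} bounds the rest by $C\ell^{-23}$. The same argument, without $\Pi$ and $J$, applies to $Q$.

Next let $\rho_x=\sum_yP_{xy}^2$ and $\gamma_{xa}=P_{xa}\sum_yP_{xy}P_{ay}$. By \eqref{eq:close} and \eqref{eq:taylor}, the increase of $\rho_x$ in one step is at most
\begin{equation}\label{eq:row}
\zeta_x=4\Re\Big(wS_{xa}\sum_yP_{xy}\overline{S_{xy}}S_{ay}\Big)+C\gamma_{xa}+CP_{xa}^2\rho_a .
\end{equation}
The first term has mean zero, and its square is at most $C\bar\rho\gamma_{xa}$ by Cauchy--Schwarz. Also $\gamma_{xa}\le\mu\bar\rho$. If $p$ is row $x$ of $P$, then
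\[
\sum_a\gamma_{xa}=\langle p,Pp\rangle\le\|P-J\|\bar\rho+2/n\le C\ell^{-10}\bar\rho,\qquad\sum_aP_{xa}^2\rho_a\le\bar\rho^2 .
\]
Thus $|\zeta_x|\le C\mu^{1/2}\bar\rho$, $\E_t\zeta_x\le C\ell^{-10}\bar\rho/k_t$ and $\E_t\zeta_x^2\le C\ell^{-10}\bar\rho^2/k_t$. By the scalar Freedman inequality, outside probability $C\rme^{-c\ell^2}$ the partial sums stay below $2\ell^{-3}\bar\rho$ for as long as $x$ is open. Columns are treated in the same way. A union bound shows that, with the stated probability, no violation occurs.
\end{proof}

\subsection{Removing the exceptional bonds}\label{sec:clean}

The first hypothesis of Proposition \ref{prop:main} is an average. It allows a small proportion of bonds to have large amplitudes, and closing such bonds can produce resonances. The next lemma disposes of all of them.

\begin{lemma}\label{lem:clean}
Under the hypotheses of Proposition \ref{prop:main}, let $A_*$ be a uniformly random set of $n_*=\lfloor K^{-2}\ell^{-22}n\rfloor$ bonds, independent of $\theta$. One can close bonds, without looking at open phases, so that with probability $1-o(1)$ the set $A$ of all remaining open bonds satisfies
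\[
A\subset A_*,\qquad|A|=(1-o(1))n_*,\qquad\eps(A)\le C\ell^{-11},\qquad\rho(A)\le C\ell^{-101}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the bounds hold outside a small set.} Put $p=K^{-2}\ell^{-22}$ and $\mu=K^{-4}\ell^{-51}$. In this step the matrices are indexed by all open bonds. Call an open bond $a$ \emph{flat} if $\sum_yP_{ay}^2$ and $\sum_yP_{ya}^2$ are at most $\mu^2$. Inspect the bonds in uniformly random order until $n_*$ remain; these form $A_*$. Close each inspected bond if it is flat at that moment, and skip it otherwise. The inspections form a run.

Let $\Phi=\sum_{x,y}P_{xy}^2$, with initial value $\Phi_0$. Sum \eqref{eq:row} over $x$ and use $\sum_a\gamma_{xa}\le\rho_x$ and $\rho_a\le1$. This gives $\E_t\Phi'\le(1+C/k_t)\Phi$, so $\E\Phi\le Cp^{-C}\Phi_0$ at all times. At most $2\Phi/\mu^2$ bonds fail to be flat at any time. Let $E$ consist of the skipped bonds and of those bonds of $A_*$ which are not flat at the beginning or not flat at the end. Put $A=A_*\setminus E$. Then
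\[
\E|E|\le Cp^{-C}\mu^{-2}\Phi_0,
\]
so $\E|E|/n_*$ is negligible. Also $\rho(A)\le\mu^2\le\ell^{-101}$.

To bound $\eps(A)$, let $\Pi$ project onto the vectors supported on the open bonds, with sum zero if $W=P$ and with no further condition if $W=Q$. Let $\Gamma$ be the inverse of $1-W$ on the range of $\Pi$, extended by zero. Eliminating the variable $a$ from the equation $(1-W)h=g$ and using \eqref{eq:W}, we see that $\Pi'\Gamma\Pi'$ is the inverse of $1-\E_wW'$ on the range of $\Pi'$. Put $Z=W'-\E_wW'$, with row and column $a$ set to zero. Then $Z=\Pi'Z\Pi'$; for $W=P$ this is because $P'$ is doubly stochastic.

As long as $\|\Gamma\|\le2K$, the bound $\|Z\|\le16\mu$ shows that $\Gamma'$ exists and has norm at most $4K$. The resolvent identity gives
\[
\Gamma'=\Pi'(\Gamma+\Delta)\Pi',\qquad\Delta=\Gamma(Z+Z\Gamma'Z)\Gamma .
\]
Set $\Delta=0$ at a skipped bond. Lemma \ref{lem:noise} applies to $\Delta$. Moreover $\E_wZ=0$, and $\E_wZ\Gamma'Z=s_aR_as_a$ with $\|R_a\|\le CK\mu$. By Cauchy--Schwarz $\|\sum_as_aR_as_a\|\le2\max_a\|R_a\|$, so $\|\E_t\Delta\|\le CK^3\mu/k_t$. Stop when $\|\Gamma\|$ first exceeds $2K$. We find that with probability $1-o(1)$ this never happens, and that at the end
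\begin{equation}\label{eq:Gamma}
\|\Gamma-\Pi\Gamma_0\Pi\|\le\ell^{-11},
\end{equation}
where the subscript $0$ marks initial values.

Each row and column of $|W_0|$ has sum at most one, and the entries in initially flat columns are at most $\mu$. Apply the Chernoff bound for sampling without replacement \cite{Hoef}. Outside probability $2n\rme^{-p/\mu}$, the initially flat columns in $A_*$ contribute at most $3p$ to every row of $|W_0|$. Schur's test then gives $\|W_0h\|\le(3p)^{1/2}\|h\|$ for $h$ supported on $A$. If $h$ also lies in the range of $\Pi$, then $Wh=(1-W)(\Gamma h-h)$ and $\Gamma_0h-h=\Gamma_0W_0h$. With \eqref{eq:Gamma} this yields
\[
\eps(A)\le2K(3p)^{1/2}+2\ell^{-11}\le C\ell^{-11}.
\]

\emph{Step 2: halving the exceptional set.} Put $\kappa=\ell^{-200}$ and $\tau=\kappa^{11}$. We may assume $0<|E|\le\tau^2n_*$. We describe a round which fails with conditional probability at most $C\kappa$. Otherwise it halves $|E|$, increases $\eps$ by at most $C\ell^{-12}$ and $\rho$ by at most $C\ell^{-102}$, and uses up at most $C\ell^2|E|/\tau$ good bonds. After at most $2\ell$ rounds $E$ is empty, and the lemma follows. The hypotheses of Lemma \ref{lem:stable}, with $n_*$ in place of $n$, hold at the start of every round.

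We first weaken the coupling of individual good bonds to $E$. For $x\in A$ put
\[
d_x=\sum_{y\in E}P_{xy},\qquad\tilde d_x=\sum_{y\in E}P_{yx},\qquad D=\sum_{x\in A}(d_x^2+\tilde d_x^2).
\]
Both $d$ and $\tilde d$ have sum at most $|E|$, so $D\le2|E|$. Let $k=\lceil|E|/\tau\rceil$. Repeat the following $k\lfloor\ell^2/2\rfloor$ times: close a bond drawn uniformly from the $k$ good bonds with the largest values of $d+\tilde d$. This is a run. We discard the event on which the conclusion of Lemma \ref{lem:stable} fails, setting $D=0$ from the time of failure.

Outside the $k$ candidates $d+\tilde d\le2\tau$, so those bonds contribute at most $4\tau|E|$ to $D$. Apply \eqref{eq:power} with $q=2$ to the rows of $S_{AE}$ and the columns of $S_{EA}$, and use \eqref{eq:PJ}:
\[
k(\E_tD'-D)\le-D+4\tau|E|+C\ell^{-10}D+C|E|^2/n_*\le-\tfrac12D+C\tau|E| .
\]
At the end of the run, therefore, $\E D\le C\tau|E|$.

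Now close all of $E$ at once. The new matrix is $S_{AA}+Y$, where
\[
Y=S_{AE}\,z(1-S_{EE}z)^{-1}S_{EA},\qquad z=\rme^{\rmi\theta_E}.
\]
As a function of the diagonal matrix $z$, the matrix $Y$ is holomorphic in the polydisc and vanishes at the origin. It has norm at most two there, because $S_{AA}+Y$ is a contraction. So its mean over $\theta_E$ is zero, and unitarity gives
\[
\E_{\theta_E}\|Yh\|^2=\|h\|^2-\|S_{AA}h\|^2=\|S_{EA}h\|^2 .
\]
Let $\Theta$ be the spectral projection of $S_{EA}^*S_{EA}$ for $[\kappa^3,1]$. Since $S_{EA}$ has rank at most $|E|$,
\[
\E_{\theta_E}\|Y(1-\Theta)\|_\HS^2\le\kappa^3|E|,\qquad\|\Theta\delta_y\|^2\le\kappa^{-3}\tilde d_y .
\]
If $\|Y\delta_y\|>\kappa$, then $\|Y(1-\Theta)\delta_y\|>\kappa/2$ or $\tilde d_y>\kappa^5/16$. The expected number of such columns is at most $4\kappa|E|+C\kappa^{-10}\E D\le C\kappa|E|$. The same holds for rows.

Let the new exceptional set consist of the bonds whose row or column of $Y$ has norm above $\kappa$. By Markov's inequality it has at most $|E|/2$ elements, outside probability $C\kappa$. On the remaining block the changes of $P$ and $Q$ have absolute row and column sums at most $3\kappa$. Hence this last operation increases $\eps$ by at most $3\kappa$ and $\rho^{1/4}$ by at most $\kappa$.
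\end{proof}

We now condition on a successful outcome of Lemma \ref{lem:clean}. Until the end of section \ref{sec:tools}, the starting matrix is the resulting $S^A$ and $n=|A|$. Close its bonds in uniformly random order, and let $A_j$ be the open set at \emph{stage} $j$, when $j$ bonds remain. Let $\cE_j$ be the event that
\begin{equation}\label{eq:regular}
\eps(A_i)\le(\log i)^{-10},\qquad\rho(A_i)\le(\log i)^{-100}\qquad\text{for all }j\le i\le n .
\end{equation}
Apply Lemma \ref{lem:stable}, with $E$ empty, between the stages $n_0=n$, $n_{i+1}=\lceil n_i/2\rceil$. Since $\sum_{i'\le i}(\log n_{i'})^{-c-1}\le C(\log n_i)^{-c}$ for $c=11$ and $c=101$, its hypotheses propagate as long as $n_i$ exceeds a constant $j_0$. Thus
\begin{equation}\label{eq:Ej}
\P(\cE_j)\ge1-C/j\qquad(j\ge j_0).
\end{equation}
Below, $\E_j$ denotes expectation given the past at stage $j$. \emph{In all expectations, quantities at stage $j$, and increments from stage $j$ to stage $j-1$, are multiplied by the indicator of $\cE_j$.}

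\subsection{Tensor powers of scattering states}\label{sec:tensor}

Write $\Psi_j=\Psi^{A_j}$ and $\Omega_j=\Psi_j\Psi_j^*$, so that $\Omega_n=1$. For an open bond $b$ let $e_b^+=\Psi_j\delta_b$ and $e_b^-=\Psi_jS^*\delta_b$, where $S$ is the current matrix. These are the states with unit input and with unit output at $b$. For either sign, $\Omega_j=\sum_be_b^\pm(e_b^\pm)^*$. Imposing $\psi_a=z(S\psi)_a$ gives
\begin{equation}\label{eq:states}
(e_b^+)'=e_b^++wS_{ab}\,e_a^+,\qquad(e_b^-)'=e_b^-+\overline{wS_{ba}}\,e_a^- .
\end{equation}
Using $e_a^-=\sum_b\overline{S_{ab}}e_b^+$ and $|1+wS_{aa}|=|w|$, we obtain
\begin{equation}\label{eq:Omega}
\Omega'=\Omega+w\,e_a^+(e_a^-)^*+\bar w\,e_a^-(e_a^+)^* .
\end{equation}
In particular $\Omega_j$ is a martingale.

\begin{lemma}\label{lem:tensor}
For every $r$ there is a constant $C_r$ such that $\E\,\Omega_j^{\otimes r}\le C_r$, as operators, for all $j\ge j_0$. More generally, if $m\ge j$ and $\Psi_j=\Psi_m\Psi_{m,j}$, then $\E_m(\Psi_{m,j}\Psi_{m,j}^*)^{\otimes r}\le C_r$.
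\end{lemma}

\begin{proof}
We use only \eqref{eq:regular}, so the second statement is the first for the process started at stage $m$. Put $\omega_b=e_b^+(e_b^+)^*+e_b^-(e_b^-)^*$. For a non-empty set $I$ of tensor factors, and for a partition $\pi$ of $\{1,\dots,r\}$, define
\[
G_I=\sum_b\omega_b^{\otimes I}\le(2\Omega)^{\otimes I},\qquad G_\pi=\bigotimes_{I\in\pi}G_I .
\]
We use two facts repeatedly. First, $\pm(uv^*+vu^*)\le tuu^*+t^{-1}vv^*$ for $t>0$. Second, $\pm X_i\le Y_i$ for all $i$ implies $\pm\bigotimes X_i\le\bigotimes Y_i$.

Work at a stage $j$ where \eqref{eq:regular} holds, and put $\eta=(\log j)^{-10}$. Then $\|Q\|\le\eta$ and $s_{ab}^2\le2\eta^3$. Let $\Delta_aG_I$ be the change of $G_I$ when $a$ is closed. If $|I|=1$, then \eqref{eq:Omega} gives $\pm\Delta_aG_I\le4\omega_a$ and $\E_w\Delta_aG_I=0$. For $|I|\ge2$ put
\[
N_a=\sum_{i\in I}\omega_a^{\otimes\{i\}}\otimes\Omega^{\otimes I\setminus\{i\}},\qquad\tilde N_a=\sum_bs_{ab}^2\,\omega_b^{\otimes I}.
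\]
These satisfy
\begin{equation}\label{eq:N}
\sum_aN_a\le C\Omega^{\otimes I},\qquad\sum_a\tilde N_a\le C\Omega^{\otimes I},\qquad\tilde N_a\le C\eta^3\Omega^{\otimes I}.
\end{equation}
We claim that
\begin{align}
\pm\Delta_aG_I&\le C\big(\omega_a^{\otimes I}+\eta N_a+\eta^{-1}\tilde N_a\big),\label{eq:two}\\
\sum_a\E_w\Delta_aG_I&\le-G_I+C\eta\,\Omega^{\otimes I}.\label{eq:one}
\end{align}

For $\sigma\in\{\pm\}^I$ let $e_b^\sigma=\bigotimes_{i\in I}e_b^{\sigma_i}$. By \eqref{eq:states} its change is $d_b^\sigma=\sum_{\emptyset\ne I'\subset I}c_{I'}e_{I'}$. Here $e_{I'}$ has the factors $e_a^{\sigma_i}$ for $i\in I'$ and $e_b^{\sigma_i}$ elsewhere, and $|c_{I'}|\le(2s_{ab})^{|I'|}$. We have
\[
\Delta_aG_I=-\omega_a^{\otimes I}+\sum_\sigma\sum_{b\ne a}\big(d_b^\sigma(e_b^\sigma)^*+e_b^\sigma(d_b^\sigma)^*+d_b^\sigma(d_b^\sigma)^*\big).
\]
For $I'\ne I$ one has $\sum_be_{I'}e_{I'}^*\le CN_a$, while $\sum_b|c_I|^2\le C\eta^3$. So the terms quadratic in $d_b^\sigma$ add up to at most $C\eta^3N_a$. The cross terms with a given $I'\ne I$ are bounded, with either sign, by
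\[
C\eta N_a+C\eta^{-1}\sum_bs_{ab}^{2|I'|}\omega_b^{\otimes I}.
\]
Those with $I'=I$ are bounded, with either sign, by $C\sum_bs_{ab}^{|I|}(\omega_a^{\otimes I}+\omega_b^{\otimes I})$. This proves \eqref{eq:two}.

After summation over $a$ these bounds are at most $C\eta\Omega^{\otimes I}$, except in two cases. If $|I'|=1$, then $\E_wc_{I'}=0$. If $I'=I$ and $|I|=2$, then $\E_wc_I$ is zero for equal signs and is $Q_{ab}/(1-P_{aa})$ for opposite signs. The latter matrix, with its diagonal removed, has norm at most $C\eta$, so it contributes at most $C\eta G_I$. This proves \eqref{eq:one}.

Now expand the change of $G_\pi$ according to the set of blocks that are changed. Terms with one changed block are covered by \eqref{eq:one}, or have mean zero. If at least two blocks change, apply \eqref{eq:two} to each, multiply out and sum over $a$. The product of the terms $\omega_a^{\otimes I}$ gives $G_{\pi'}$ for a strictly coarser partition $\pi'$. Every other product contributes at most $C\eta\Omega^{\otimes r}$, by \eqref{eq:N}. Indeed, if a factor $\eta^{-1}\tilde N_a$ occurs, bound it by $C\eta^2\Omega^{\otimes I}$ and sum over $a$ in another factor, at a cost of at most $C/\eta$. Otherwise sum over $a$ in a factor $\eta N_a$. Therefore
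\[
j(\E_jG_\pi'-G_\pi)\le-1_{\{|\pi|<r\}}G_\pi+C\sum_{\pi'\text{ strictly coarser}}G_{\pi'}+C\eta\,\Omega^{\otimes r}.
\]
For a large constant $\Lambda$, the operator $H=\sum_\pi\Lambda^{r-|\pi|}G_\pi$ thus satisfies $\E_jH'\le(1+C\eta/j)H$. It is comparable with $\Omega^{\otimes r}$, and $\sum_jj^{-1}(\log j)^{-10}<\infty$.
\end{proof}

\subsection{Gaussian overlaps}\label{sec:overlap}

Put $m=\lfloor\log\log n\rfloor$. Call a sequence of vectors $u\in\CC^n$ \emph{spread} if $\|u\|=O(1)$ and $\|Su\|_4=O(1/\ell)$, where $S$ is the starting matrix. Linear combinations of spread vectors are spread.

\begin{lemma}\label{lem:clt}
If $u,v$ are spread, $\|u\|,\|v\|\to1$ and $|\langle u,v\rangle|\le1/\ell$, then for every $r$,
\[
m^r\,\E|\langle u,\Omega_mv\rangle|^{2r}\to2^rr! .
\]
\end{lemma}

\begin{proof}
The first two steps apply to arbitrary spread vectors. Put $\alpha_b^\pm(u)=\langle u,e_b^\pm\rangle$ and $Z_j=\langle u,\Omega_jv\rangle$. By Lemma \ref{lem:tensor}, $\|\alpha^\pm(u)\|^2=\langle u,\Omega_ju\rangle$ and $Z_j$ have bounded moments of all orders.

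\emph{Step 1: moment bounds.} Fix a sign and $q\ge2$. Let $\phi_b=|\alpha_b^\pm(u)|^2$ and $F_q(j)=\sum_b\phi_b^q$. By the Riesz--Thorin theorem, $P-J$ and its transpose have norm at most $2\|P-J\|^{2/q}$ in the $q$-norm. H\"older's inequality gives
\[
\sum_{a,b}\phi_aP_{ab}\phi_b^{q-1}\le2\|P-J\|^{2/q}F_q+\|\phi\|_1\,j^{1/q-1}F_q^{1-1/q},
\]
and likewise for the transpose. Insert this in \eqref{eq:power} and use Young's inequality. For $j\ge m$ and large $n$ we get $\E F_q(j-1)\le(1-\frac1{2j})\E F_q(j)+Cj^{-q}$, so
\begin{equation}\label{eq:F}
\E F_q(j)\le C(j/n)^{1/2}F_q(n)+Cj^{1-q}.
\end{equation}
For $m\le j\le\ell$ the right side is at most $Cj^{1-q}$.

By \eqref{eq:Omega}, the increment of $Z$ at stage $j$ is
\begin{equation}\label{eq:zeta}
\zeta_j=w\,\alpha_a^+(u)\overline{\alpha_a^-(v)}+\bar w\,\alpha_a^-(u)\overline{\alpha_a^+(v)} .
\end{equation}
For the minus sign $F_2(n)=O(\ell^{-4})$. Hence Cauchy--Schwarz and \eqref{eq:F} give
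\[
\sum_{j>\ell}\E|\zeta_j|^2\le C\sum_{\ell<j\le n}\frac1j\big((j/n)^{1/4}\ell^{-2}+j^{-1/2}\big)\le C\ell^{-1/2}.
\]
Interpolating with the bounded higher moments, $Z_{\lfloor\ell\rfloor}-\langle u,v\rangle$ is $O(\ell^{-c_q})$ in $L^q$ for some $c_q>0$. For $m\le j\le\ell$ we have $\E|\zeta_j|^q\le Cj^{-q}$, again by \eqref{eq:F}. Burkholder's inequality now yields
\begin{equation}\label{eq:Z}
\E|Z_j-\langle u,v\rangle|^q\le Cj^{-q/2}\qquad(m\le j\le m^4).
\end{equation}

\emph{Step 2: a law of large numbers.} Write $\alpha=\alpha^+(u)$, $\beta=\alpha^-(v)$ and $Y_j=\sum_b|\alpha_b\beta_b|^2$. We claim that
\begin{equation}\label{eq:lln}
\max_{m\le j\le m^2}\E\big|jY_j-\|u\|^2\|v\|^2\big|\to0 .
\end{equation}
By \eqref{eq:states},
\[
\alpha_b'\beta_b'=\alpha_b\beta_b+wS_{ab}\alpha_a\beta_b+\overline{wS_{ba}}\alpha_b\beta_a+|w|^2Q_{ab}\alpha_a\beta_a .
\]
Take the squared modulus, average over $w$, and sum over $a$ and $b\ne a$. Put $F=\sum_b(|\alpha_b|^4+|\beta_b|^4)$ and $\eta=(\log j)^{-10}$. Terms with three or more entries of $S$ contribute $O(\eta F)$. So do the terms $b=a$ and the replacement of $\E_w|w|^2$ by one. Thus
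\begin{align*}
j(\E_jY'-Y)&=-Y+2\sum_{a,b}P_{ab}|\alpha_a|^2|\beta_b|^2+2\Re\sum_{a,b}Q_{ab}\alpha_a\beta_a\overline{\alpha_b\beta_b}+O(\eta F)\\
&=-Y+\frac2j\|\alpha\|^2\|\beta\|^2+O(\eta F).
\end{align*}
By \eqref{eq:F} and \eqref{eq:Z}, for $m\le j\le m^4$ the conditional mean increment of $Y_j/j$ is therefore $2\|u\|^2\|v\|^2j^{-3}+o(j^{-3})$ in $L^1$.

Let $h=\max_b(|\alpha_b|+|\beta_b|)$. Up to $O(h^4)$, the increment $Y'-Y$ consists of the term
\[
2\Re\Big(w\alpha_a\sum_bS_{ab}\bar\alpha_b|\beta_b|^2\Big)
\]
and its analogue for $\beta$. Since $S$ is unitary, their mean squares over $a$ are $O(h^8)$. By \eqref{eq:F} with $q=8$, we have $\E h^8\le Cj^{-7/2}$. So the martingale part of $Y_i/i$ between stages $j^2$ and $j$ has variance $O(j^{-9/2})$. Finally $\E Y_{j^2}/j^2=O(j^{-4})$. Summing the increments gives $Y_j/j=\|u\|^2\|v\|^2j^{-2}+o(j^{-2})$ in $L^1$, which is \eqref{eq:lln}.

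\emph{Step 3: the limit.} Polarizing \eqref{eq:lln} in each of its two vectors gives
\[
j\sum_b\alpha_b^+(u)\overline{\alpha_b^+(v)}\,\alpha_b^-(u)\overline{\alpha_b^-(v)}=\langle u,v\rangle^2+o(1)
\]
in the same sense. Under the hypotheses of the lemma, \eqref{eq:zeta} and \eqref{eq:Ej} now show that, in probability,
\[
m\sum_{m<j\le m^2}\E_j|\zeta_j|^2\to2,\qquad m\sum_{m<j\le m^2}\E_j\zeta_j^2\to0 .
\]
Also $m^2\sum_{m<j\le m^2}\E|\zeta_j|^4\to0$. By the martingale central limit theorem \cite[Corollary 3.1]{HH}, $m^{1/2}(Z_m-Z_{m^2})$ tends in law to a circular complex Gaussian of variance two. By \eqref{eq:Z}, $m^{1/2}Z_{m^2}\to0$ and all moments of $m^{1/2}Z_m$ are bounded. Hence the moments converge.
\end{proof}

\subsection{Proof of the main proposition}

\begin{proof}[Proof of Proposition \ref{prop:main}]
A uniform sample of $k$ bonds from $A_*$ is a uniform sample from all the bonds, independent of $\theta$. By Lemma \ref{lem:clean}, it can be coupled, outside probability $o(1)$, with $k$ independent uniform bonds $x_1,\dots,x_k$ of the set $A$. So it suffices to treat the matrix fixed at the end of section \ref{sec:clean}.

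\emph{Scattering states are Gaussian.} Let $u=\rme^{-\rmi\chi}\delta_x$, with the bond $x$ and the phase $\chi$ uniform. Let $g$ be a complex Gaussian vector with covariance $n^{-1}$ times the identity. Both are independent of the closing process. Fix $r$ and put
\[
T=\E(uu^*)^{\otimes r}-\E(gg^*)^{\otimes r},\qquad T_j=(\Psi_j^*)^{\otimes r}\,T\,\Psi_j^{\otimes r}.
\]
If $\tilde u,\tilde g$ are independent copies, then
\[
\E\|T_m\|_\HS^2=\E|\langle u,\Omega_m\tilde u\rangle|^{2r}-2\E|\langle u,\Omega_mg\rangle|^{2r}+\E|\langle g,\Omega_m\tilde g\rangle|^{2r}.
\]
Outside probability $O(n^{-1/2})$, each of the three pairs satisfies the hypotheses of Lemma \ref{lem:clt}, uniformly. By Lemma \ref{lem:tensor} the remaining event contributes $O(n^{-1/4})$. The leading terms cancel, so
\[
\E\|T_m\|_\HS^2=o(m^{-r}).
\]

Now fix $j\ge j_0$ and write $V=\Psi_{m,j}$. Then
\[
\|T_j\|_\HS^2\le\|V\|^{2r}\,\|T_mV^{\otimes r}\|_\HS^2\le(\Tr VV^*)^r\,\Tr\big(T_m^2(VV^*)^{\otimes r}\big).
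\]
By Lemma \ref{lem:tensor}, on $\cE_j$ the first trace has mean $O(m)$ and the second has mean $o(m^{-r})$. Hence $T_j\to0$ in probability on $\cE_j$, for every $r$.

Condition on $\theta$ and $A_j$. The vector $\Psi_j^*g\in\CC^j$ is then Gaussian with covariance $\Psi_j^*\Psi_j/n$, which is tight on $\cE_j$. The entries of $T_j$ are the differences between its moments of bidegree $(r,r)$ and those of $\Psi_j^*u$. Moments of unequal bidegree vanish for both vectors. By the method of moments, the Prokhorov distance between the two conditional laws tends to zero in probability on $\cE_j$.

\emph{Invariance of the limit.} With probability $1-o(1)$ the bonds $x_i$ are distinct and lie in the complement $c$ of $A_j$. Let $\Psi_c=(1-U_{cc})^{-1}U_{cA_j}$ be the corresponding block of $\Psi_j$. Taking the adjoint of $\Psi_j=U^*(U\Psi_j)$ gives $U_{A_jc}(1-U_{cc})^{-1}=U^{A_j}\Psi_c^*$. The formula for a block inverse therefore reads
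\[
[(1-U)^{-1}]_{cc}=(1-U_{cc})^{-1}+\Psi_cR\Psi_c^*,\qquad R=(1-U^{A_j})^{-1}U^{A_j}.
\]
Restrict this to $x_1,\dots,x_k$ and conjugate by $\rme^{\rmi\chi}$. We obtain
\begin{equation}\label{eq:final}
(1-\Sigma_k)^{-1}=\rme^{\rmi\chi}(1-Y)^{-1}\rme^{-\rmi\chi}+XRX^* .
\end{equation}
Here $Y$ is the block indexed by the $x_i$ in the scattering matrix of $A_j\cup\{x_1,\dots,x_k\}$. The rows of $X$ are conditionally independent copies of $u^*\Psi_j$.

The set $A_j\cup\{x_1,\dots,x_k\}$ is uniform and independent of $\theta$. By \eqref{eq:regular} and \eqref{eq:Ej}, $\|Y\|\le k(\log j)^{-25}$ outside probability $C/j+o(1)$. The matrix $R$ is tight, because the law of $U^{A_j}$ is invariant under scalar rotations. On $\cE_j$ we may therefore replace $X$, as $n\to\infty$, by a matrix whose rows are conditionally independent copies of $g^*\Psi_j$. After that replacement the law of $XRX^*$ is invariant under conjugation by $\mathrm U(k)$.

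Since $\Sigma_k$ is unitary, $(1-\Sigma_k)^{-1}=\frac12+\rmi H$ with $H$ Hermitian. The map $H\mapsto1-(\frac12+\rmi H)^{-1}$ is Lipschitz and commutes with conjugation. Let $n\to\infty$ and then $j\to\infty$ in \eqref{eq:final}. It follows that every limit law of $\Sigma_k$ is invariant under conjugation. It is also invariant under left multiplication by diagonal unitary matrices, because the phases $\theta_{x_i}$ are uniform. Every unitary matrix is conjugate to a diagonal one. So the limit law is invariant under all left translations, and it is Haar measure.
\end{proof}

\section{Applications}\label{sec:appl}

We return to interval maps. The scattering theorem comes first, since the spectral theorems are deduced from it.

\subsection{Scattering statistics}\label{sec:scatt}

The \emph{itinerary} of a point is the sequence $\omega_0,\omega_1,\dots$ of base cells visited by its orbit. Under Lebesgue measure it is a Markov chain with transition probabilities $1/|f'|$. Let $\cT$ be the transfer operator of $f$. It acts as $B^T$ on functions constant on the cells $I_x$, and it preserves the functions constant on base cells. We use ergodicity only through two consequences.
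\begin{itemize}
\item[(a)] Among any $M$ consecutive terms of an itinerary, at least one has $|f'|\ge2$.
\item[(b)] $1-\cT$ is injective on the functions of mean zero that are constant on base cells.
\end{itemize}
If (a) failed, there would be a cycle of base cells with slopes $\pm1$, and an iterate of $f$ would be the identity on a cell. Property (b) holds because invariant densities are constant. By (a), any prescribed continuation of an itinerary by $t$ terms has conditional probability at most $2^{-\lfloor t/M\rfloor}$.

\begin{lemma}\label{lem:gap}
For real vectors $h$ with sum zero, $\langle h,(1-P)h\rangle\ge\gamma\|h\|^2$, where $\gamma=c(\log N)^{-2}$ and $c>0$.
\end{lemma}

\begin{proof}
Prescribing $\omega_0,\dots,\omega_t$ defines a cylinder. This is an interval of length at most $2^{-\lfloor t/M\rfloor}$ which $f^t$ maps affinely onto a base cell. Each $I_x$ is a union of such cylinders and at most two pieces of cylinders. Let $\Pi_0$ be the operator of averaging over base cells. It follows that $(1-\Pi_0)\cT^t1_{I_x}$ has $L^1$ norm at most $4\cdot2^{-\lfloor t/M\rfloor}$. So for some $t=O(\log N)$ we have $\|(1-\Pi_0)\cT^th\|\le\|h\|/N$ for all $h\in\R^N$.

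Let $h$ have sum zero and put $g=(1-\cT)h$. Then $\|h-\cT^th\|\le t\|g\|$. By (b),
\[
\|\Pi_0\cT^th\|\le C\|(1-\cT)\Pi_0\cT^th\|\le C\big(\|g\|+2\|h\|/N\big).
\]
Hence $\|h\|\le C(\log N)\|g\|$ for large $N$. Since $B$ is a contraction, $\|g\|^2\le2\langle h,(1-B)h\rangle$. Finally, by \eqref{eq:quant},
\[
\langle h,(1-P)h\rangle=\tfrac12\sum_{x,y}P_{xy}(h_x-h_y)^2\ge c_0\langle h,(1-B)h\rangle .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cue}]
We construct a set $A$ of bonds for which $S^A$ satisfies the hypotheses of Proposition \ref{prop:main}. Returns to $A$ will usually take long enough for amplitudes to become small, but never so long that two paths interfere. The construction is a randomized form of the marker method of symbolic dynamics \cite{Krieger}. Negligible now refers to powers of $\log N$. Put
\[
T=\lfloor(\log N)^{1/4}\rfloor,\qquad D=T^3,\qquad H=3D .
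\]

\emph{Generic bonds.} Call $x$ \emph{smooth} if $\omega_0,\dots,\omega_{H+T}$ are constant on $I_x$. At most $M^{H+T+1}=N^{o(1)}$ bonds are not smooth. A smooth bond has words $\mathsf w_t(x)=(\omega_t,\dots,\omega_{t+T})$ for $0\le t\le H$. Call $x$ \emph{generic} if every bond reached from it in at most $D$ steps, including $x$ itself, is smooth, and if its words are distinct.

For $t<t'$, the equation $\mathsf w_t=\mathsf w_{t'}$ prescribes $\omega_{t'+1},\dots,\omega_{t'+T}$ in terms of the earlier itinerary. So it has probability at most $2^{-\lfloor T/M\rfloor}$. All in- and out-degrees are at most $M$. Therefore the non-generic bonds, together with their successors, form a negligible fraction of all bonds.

Distinct paths of length at most $H$ from a generic bond $x$ have distinct endpoints. For equal lengths $t$ this holds because $f^t$ is injective on $I_x$. For different lengths it holds because the itineraries in the final cell begin with $\mathsf w_t(x)$.

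\emph{The set $A$.} Give every word an independent uniform label in $[0,1]$. A smooth bond is a \emph{marker} if the label of $\mathsf w_T$ is strictly smaller than that of $\mathsf w_t$ for all $t\ne T$ in $[0,2T]$. No path of length $1\le t\le T$ leads from a marker $x$ to a marker, since each of $\mathsf w_T(x)$ and $\mathsf w_{T+t}(x)$ would then have the smaller label. Let $A$ consist of
\begin{itemize}
\item[(i)] the markers;
\item[(ii)] the non-generic bonds and their successors;
\item[(iii)] the generic bonds from which some path of length $D$ meets no marker after its start.
\end{itemize}
Whether the $t$-th bond of a path from a generic bond $x$ is a marker depends, for $t\le D$, only on the labels of $\mathsf w_t(x),\dots,\mathsf w_{t+2T}(x)$. This event has probability $1/(2T+1)$. Using disjoint windows, we see that a generic bond is of type (iii) with probability at most $\rme^{-T/5}$.

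Each word has Lebesgue measure at most $2^{-\lfloor T/M\rfloor}$. So all but a negligible fraction of the $k$-tuples of bonds contain no bond of type (ii) and no two bonds sharing a word. Such a tuple lies in $A^k$ with probability $(2T+1)^{-k}+O(\rme^{-T/5})$. Hence for any function $F$ of $k$ bonds with $|F|\le1$,
\begin{equation}\label{eq:sample}
\E\Big[\Big(\frac{2T+1}N\Big)^k\sum_{\mathbf x\in A^k}F(\mathbf x)\Big]=\frac1{N^k}\sum_{\mathbf x}F(\mathbf x)+o(1).
\end{equation}
Taking $F=1$ shows that $(2T+1)|A|/N\to1$ in every $L^q$. In particular, with probability $1-o(1)$ the set $A$ has size comparable to $N/T$, and all but a negligible fraction of its bonds are generic markers. Fix such labels.

\emph{The hypotheses hold for $S^A$.} Every path of length $D$ from a bond outside $A$ meets $A$. Expanding \eqref{eq:UA}, the entry $S^A_{xy}$ is thus a sum over paths from $x$ to $y$ of length at most $D+1$ with interior outside $A$. There is at most one such path. For generic $x$ we proved this above, and for other $x$ all successors lie in $A$. So, whatever the closed phases, $P^A_{xy}=|S^A_{xy}|^2$ is the first-return matrix of the Markov chain $P$.

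A path between markers has length greater than $T$. By (a) and \eqref{eq:quant} its probability is at most $(1-c_0)^{\lfloor T/M\rfloor}$. Therefore
\[
\sum_{x,y}(P^A_{xy})^2\le|A|(1-c_0)^{\lfloor T/M\rfloor}+2\,\#\{\text{non-markers in }A\},
\]
which is a negligible multiple of $|A|$.

Given a real vector $h$ on $A$, extend it to $\tilde h$ with $(1-P)\tilde h=0$ outside $A$. By Lemma \ref{lem:gap},
\begin{equation}\label{eq:gapA}
\langle h,(1-P^A)h\rangle=\langle\tilde h,(1-P)\tilde h\rangle\ge\gamma\min_{s\in\R}\sum_{x\in A}(h_x-s)^2 .
\end{equation}
So $1-P^A$ has an inverse of norm at most $1/\gamma$ on vectors with sum zero.

If $Q^A_{xy}=S^A_{xy}\overline{S^A_{yx}}$ is non-zero, then $x$ and $y$ lie on a closed path of length at most $2D+2\le H$. Hence neither is generic. Thus $Q^A$ is supported on a block containing at most half of $A$, and $|Q^A_{xy}|\le\frac12(P^A_{xy}+P^A_{yx})$. For $h$ supported on that block the right side of \eqref{eq:gapA} is at least $\gamma\|h\|^2/2$. It follows that $\|Q^A\|\le1-\gamma/2$.

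\emph{Conclusion.} Let $\varphi$ be continuous on $\mathrm U(k)$, with $|\varphi|\le1$ and Haar mean zero. Let $F(\mathbf x)$ be the mean of $\varphi(\rme^{\rmi\chi}U^{\mathbf x}\rme^{-\rmi\chi})$ over $\theta$ and $\chi$, and put $F=0$ on tuples with repetitions. This function does not depend on the labels. Apply Proposition \ref{prop:main} to $S^A$, conditionally on the labels and the closed phases. It shows that the average of $F$ over $A^k$ tends to zero in probability. By \eqref{eq:sample}, its average over all tuples tends to zero.
\end{proof}

\subsection{Spectral statistics}\label{sec:spectral}

The points of $\Xi_v$ are the times at which a line of direction $v$ meets the surface $\det[1-U(\theta)]=0$. We shall show that these times hardly depend on the direction. We may then take a direction supported on $k$ bonds, for which they are the eigenphases of the scattering matrix.

For $\theta\in\R^N$ let $\vartheta_j\in[0,2\pi)$ be the eigenphases of $U(\theta)$, and put
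\[
\cN(\theta)=\frac1{2\pi}\Big(\sum_x\theta_x-\sum_j\vartheta_j\Big).
\]
Differences of values of $\cN$ are integers, and $\cN(\theta)-\sum_x\theta_x/2\pi$ is bounded and periodic. Along a line $\theta+tv$ the eigenphases have analytic branches with derivatives $\sum_xv_x|\psi_j(x)|^2$, where the $\psi_j$ are orthonormal eigenvectors; compare \cite[Lemma 4.1]{BW}. The function $\cN$ counts with sign the passages of these branches through $2\pi\mathbb Z$. So it is non-decreasing in each variable, and for positive $v$,
\begin{equation}\label{eq:count}
\Xi_v(s,s']=\cN(\theta+2\pi s'v)-\cN(\theta+2\pi sv).
\end{equation}
The right side is bounded, periodic, and locally constant off a closed null set. Weyl's theorem for Riemann integrable functions therefore applies to any function of finitely many such counts, as in \cite{BW}. This identifies $\Xi_\lambda$ and $\Xi_\theta$ with the energy-averaged spectra.

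For any $v\in\R^N$ define
\[
\|v\|_*=\sup_{t>0}\frac1t\,\E\big|\cN(\theta+2\pi tv)-\cN(\theta)\big| .
\]
By translation invariance of the law of $\theta$ this is a seminorm, and by monotonicity $\|v\|_*\le\|v\|_1$. If $V\in\mathrm U(k)$ has simple spectrum and unit eigenvectors $\phi_j$, let $r(V)\le1$ be the norm of the matrix $(|\phi_j(x)|^2-1/k)_{j,x}$. Otherwise put $r(V)=1$.

\begin{lemma}\label{lem:crofton}
Let $v$ be supported on a set $A$ of $k$ bonds. Almost surely, $\cN(\theta+v)-\cN(\theta)$ equals the corresponding increment for the matrix $S^A$. Moreover,
\[
\|v\|_*\le\Big|\sum_xv_x\Big|+k^{1/2}\|v\|\;\E\,r(U^A).
\]
The Haar mean $r_k$ of $r$ on $\mathrm U(k)$ tends to zero as $k\to\infty$.
\end{lemma}

\begin{proof}
Off the surface, $\cN(\theta)=\frac1{2\pi}\sum_x\theta_x-\frac1\pi\Im\Tr\log(1-U)-N/2$, with the principal logarithm. We have
\[
\Tr\log(1-U)=\Tr\log(1-U_{cc})+\Tr\log(1-U^A).
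\]
This follows from Schur's determinant formula by continuity along $tU$, $0\le t\le1$, since all three matrices are strict contractions for $t<1$. The middle term does not involve $\theta_A$, which proves the first claim.

Add a common uniform angle to the phases in $A$, which does not change their law. Averaged over this angle, the absolute net number of passages of an eigenphase of $U^A$ is its absolute displacement divided by $2\pi$. It therefore suffices to bound the sum of the speeds along the line, and
\[
\sum_j\Big|\sum_xv_x|\phi_j(x)|^2\Big|\le\Big|\sum_xv_x\Big|+k^{1/2}\|v\|\,r(U^A).
\]

For the last claim (compare \cite{Berk}), the eigenvectors of a Haar matrix may be taken to be the rows of a Haar matrix. Finitely many of the entries $k^{1/2}\phi_j(x)$ converge, with all moments, to independent standard complex Gaussians. Hence $k\sum_x|\phi_i(x)|^2|\phi_j(x)|^2$ tends to one in $L^2$ for $i\ne j$, and is bounded in $L^2$ for $i=j$. So
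\[
\E\,r^4\le\sum_{i,j}\E\Big(\sum_x|\phi_i(x)|^2|\phi_j(x)|^2-\frac1k\Big)^2\to0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gue}]
Let $v$ be either of the two directions, so that $v_x\le C_0/N$. Choose disjoint uniformly random sets $A',A''$ of $k$ bonds, and put
\[
v'=\frac1k1_{A'},\qquad v''=\frac Nk\,v\,1_{A''}.
\]
Then $\|v'-v''\|\le Ck^{-1/2}$ and $\E|\sum_x(v'_x-v''_x)|\le Ck^{-1/2}$. The mean of $v''$ given $A'$ is within $O(k/N)$ of $v$ in the $1$-norm. The function $r$ is bounded, continuous Haar almost everywhere, and invariant under diagonal conjugation. By convexity, Lemma \ref{lem:crofton} and Theorem \ref{thm:cue},
\begin{equation}\label{eq:direction}
\limsup_{N\to\infty}\E\|v'-v\|_*\le\limsup_{N\to\infty}\E\|v'-v''\|_*\le C\big(k^{-1/2}+r_{2k}\big).
\end{equation}

Since $\cN$ has integer increments,
\[
\P\big(\cN(\theta+2\pi sv)\ne\cN(\theta+2\pi sv')\big)\le|s|\,\E\|v'-v\|_* .
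\]
By Lemma \ref{lem:crofton}, the right side of \eqref{eq:count} with $v'$ in place of $v$ counts the $t\in(s,s']$ for which $\rme^{-2\pi\rmi t/k}$ is an eigenvalue of $U^{A'}$. As $N\to\infty$ these counts converge jointly to those of a Haar matrix in $\mathrm U(k)$. As $k\to\infty$ the latter converge to the counts of $\mathrm{Sine}$ \cite{Mehta}, and the right side of \eqref{eq:direction} tends to zero. Thus $\Xi_v\to\mathrm{Sine}$ in law.

For the correlation measures it is enough to bound the moments of $\nu=\Xi_v(0,s]$. We adapt the argument of \cite{CGK}. Increase the coordinates one at a time in \eqref{eq:count}. This writes $\nu=\sum_x\nu_x$, where $\nu_x\ge0$ has mean $sv_x$ given all phases except $\theta_x$. Raising $\theta_x$ by less than $2\pi$ raises $\cN$ by zero or one. So if $\nu^{(x)}$ is $\nu$ with $\theta_x$ resampled, then $\nu\le\nu^{(x)}+1$. Hence
\[
\E\nu^{q+1}\le\sum_x\E\big[\nu_x(\nu^{(x)}+1)^q\big]=s\,\E(\nu+1)^q,
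\]
and all moments are bounded uniformly in $N$.

It remains to treat the spacings. Let $e_N(s)=\P(\Xi_\lambda(0,s]=0)$, and let $g_j$ be the spacings of the $\lambda$-spectrum scaled by $|L|/2\pi$. By \eqref{eq:count} their average tends to one, so their empirical distributions are tight. A gap $g$ contains an empty interval of length $s$ for a set of starting points of measure $(g-s)_+$. By Weyl's theorem,
\[
\frac1n\sum_{j\le n}(g_j-s)_+\to e_N(s).
\]
Pointwise convergence of convex functions implies convergence of their derivatives wherever the limit is differentiable. So $P_\lambda$ exists and gives mass $-e_N'(s)$ to $(s,\infty)$ for almost every $s$. Rotation invariance gives the same relation between $P_\theta$ and $\Xi_\theta$. As $N\to\infty$, $e_N$ converges to the gap probability of $\mathrm{Sine}$, whose second derivative is $p_{\rm GUE}$. A second use of convexity completes the proof.
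\end{proof}

\subsection{Maps that are not ergodic}

\begin{proof}[Proof of Theorem \ref{thm:br}]
The matrix $S$ is block diagonal with respect to the classes, and different blocks carry independent phases. So $\Xi_v$ is an independent superposition of one process for each class.

Push the cells of a chaotic class together, keeping their order, and rescale. This gives a Markov map with a single class, so (b) holds. A cycle of cells with slopes $\pm1$ would be a class of its own, so (a) holds too. The proof of Theorem \ref{thm:gue} therefore applies, and the class contributes a sine process of intensity $m_i$.

On a periodic class the bonds form disjoint cycles of length at most $2M$. Each cycle contributes an arithmetic progression with spacing at least $cN$ and an independent uniform shift. Their superposition converges to a Poisson process.

A map consisting of a single chaotic class is ergodic, because its itineraries separate points and form an irreducible Markov chain. So if $f$ is not ergodic, then \eqref{eq:lengths} shows that all subsequential limits of the weights have $m_i<1$ for $i\ge1$. The pair correlation function of the limit then equals $1-\sum_{i\ge1}m_i^2>0$ at the origin, whereas that of $\mathrm{Sine}$ vanishes there.
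\end{proof}

\end{document}
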